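# Unpredicted Serre Weights for Tame Galois Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an irreducible, odd, $n$-dimensional mod $p$ representation of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ which is tamely ramified at $p$. Herzig conjectured that the regular Serre weights of $\rho$ are obtained by reflecting the Jordan–Hölder factors of a Deligne–Lusztig representation. We disprove this conjecture for every even $n\ge 8$ and every prime $p>n+3$. We show that its analogue for definite unitary groups fails for every $n\ge4$ and every $p>n+1$, and in that case we identify a modular weight which the recipe omits.

## 1 Introduction

Let $p$ be a prime and let $\rho:\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)\to GL_n(\bar{\mathbb F}_p)$ be irreducible, odd and tamely ramified at $p$. Denote by $W(\rho)$ the set of regular Serre weights $F$ such that $\rho$ is attached to a Hecke eigenclass in $H^e(\Gamma_1(N),F)$ for some $e$ and some $N$ prime to $p$. Here $\Gamma_1(N)\subset SL_n(\mathbb Z)$. Herzig associates to $\tau=\rho|_{I_p}$ a characteristic zero representation $V(\tau)$ of $GL_n(\mathbb F_p)$, defines an operator $\mathcal R$ on Serre weights, and conjectures ([H1], Conjecture 1.1) that
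$$W(\rho)=W^?(\tau):=\mathcal R\big(\mathrm{JH}(\overline{V(\tau)})\big).$$
In this paper we construct regular modular weights lying outside $W^?(\tau)$.

Progress on this conjecture has mostly concerned sufficiently generic $\tau$. For definite unitary groups, and under various technical hypotheses, Emerton–Gee–Herzig [EGH] treat locally irreducible representations of dimension three. Le–Le Hung–Levin [LLL] prove weight elimination in every dimension, and Le–Le Hung–Levin–Morra [LLLM] prove the predicted equality. See [LL] for CM fields.

Without genericity, Gee–Herzig–Savitt [GHS] propose a description of the weights through crystalline lifts, and show that it agrees generically with Herzig's. Bhatt–Gee–Kisin [BGK] constrain the reductions of all crystalline representations of $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$. Bartlett–Le Hung–Levin [BLL] prove a Breuil–Mézard form of the weight conjecture in dimension three. To our knowledge, no counterexample to Herzig's conjecture was known.

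The paper has two parts. The first (sections 2 and 3) concerns representations of $GL_n(\mathbb F_p)$. The second (sections 4 and 5) concerns automorphic forms.

In section 2 we prove two character identities, one for parabolic inductions and one for $V(\tau)$. In section 3 we apply them to the type
$$\tau_k=\bigoplus\nolimits_{i=0}^{k-1}\omega_k^{mp^i},\qquad m=\sum\nolimits_{i=1}^k d_ip^{i-1},\qquad d=(-1,0,0,2,4,5,\dots,k-1),$$
where $k\geq4$, and $d=(-1,0,0,2)$ if $k=4$. We find a parabolic induction all of whose constituents are regular and exactly one of whose constituents is predicted.

In section 4 we show that this is incompatible with weight cycling. Write $F[\eta]$ for the Serre weight of highest weight $\eta-(k-1,\dots,1,0)$, and set
$$\mu=(k-1,\dots,4,3,\;0,\,-1,\,-p),\qquad \alpha=(k-1,\dots,4,3,\;0,\,1-p,\,-1-p).$$
The following combines Theorems 3.6 and 4.2.

**Theorem A** *Let $k\ge4$ and $p>k+1$. The weights $F[\mu]$ and $F[\alpha]$ are regular. The first belongs to $W^?(\tau_k)$ and the second does not. Let $\bar r$ be a Galois representation attached to a definite unitary group of rank $k$, with restriction to inertia $\tau_k$ at a split place with completion $\mathbb Q_p$. If $\bar r$ is modular of weight $F[\mu]$ at that place, then it is modular of weight $F[\alpha]$.*

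For $k=4$ the type is given by the conjugates of $\omega_4^{2-p}$, and the omitted weight is $F(0,-2,-p,-1-p)$.

The weight $\mu$ is not essentially self-dual, so it carries no cuspidal cohomology of $GL_{k/\mathbb Q}$ in characteristic zero. In section 5 we therefore use the type $\tau_k\oplus(\tau_k^\vee\otimes\omega^{2k})$ and cycle weights inside the Levi subgroup $GL_k\times GL_k$. This disproves the original conjecture (Theorem 5.3):

**Theorem B** *Let $n\ge8$ be even and let $p>n+3$. There are infinitely many irreducible, odd representations $\rho:\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)\to GL_n(\bar{\mathbb F}_p)$, tamely ramified at $p$, such that $W(\rho)\not\subset W^?(\rho|_{I_p})$.*

Our types are not generic, so there is no conflict with the theorems recalled above. We do not decide the conjecture over $\mathbb Q$ for $n=4,6$ or for odd $n\geq 3$. The theorem of [BGK] is used only to identify the extra weight in Theorem A as $F[\alpha]$. Neither disproof depends on it.

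*Conventions* We fix $\bar{\mathbb Q}\subset\bar{\mathbb Q}_p\simeq\mathbb C$. We write $\omega_k$ for a fundamental character of niveau $k$, and $\omega=\omega_1$. The cyclotomic character has Hodge–Tate weight $1$. The standard basis of $\mathbb Z^n$ is $(e_i)$, and we put $\mathbf 1_S=\sum_{i\in S}e_i$ and $\mathbf 1=(1,\dots,1)$. The sum of the entries of $g\in\mathbb Z^n$ is $|g|$, and the *gaps* of $g$ are the integers $g_i-g_{i+1}$.

# Part I. Serre weights for $GL_n(\mathbb F_p)$

## 2 Character identities

### 2.1 Weights and Herzig's recipe

Let $\delta=(n-1,\dots,1,0)$, let $w_0$ reverse the entries of a vector, and let $\le$ be the dominance order. A vector is *restricted* if its gaps lie in $[0,p-1]$. For dominant $b$, let $\nabla(b)$ be the dual Weyl module of $GL_{n/\bar{\mathbb F}_p}$ and $L(b)$ its socle. The superscript $(1)$ denotes Frobenius twist.

The Serre weights are the restrictions $F(b)$ of the $L(b)$ to $GL_n(\mathbb F_p)$, for $b$ restricted and taken modulo $(p-1)\mathbb Z\mathbf 1$. The weight $F(b)$ is *regular* if no gap of $b$ equals $p-1$.

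For $h\in\mathbb Z^n$ set $A_h=\sum_{w\in S_n}\mathrm{sgn}(w)e^{wh}$ and $[h]=A_h/A_\delta$. If $\eta$ is strictly decreasing, then $[\eta]$ is the character of $\nabla(\eta-\delta)$, and we write $L[\eta]=L(\eta-\delta)$. The regular Serre weights are the $F[\eta]=F(\eta-\delta)$ with $\eta$ strictly decreasing and restricted.

For $\eta$ dominant, write $g\preceq\eta$ if the decreasing rearrangement of $g$ is $\le\eta$ and $g$ is congruent modulo $p$ to a permutation of $\eta$. By the linkage principle, if $L[\eta']$ occurs in $[\eta]$ then $\eta'\preceq\eta$. If $\eta_1-\eta_n\le p$, then $[\eta]$ is irreducible ([J2], II.6.13 and II.5.6).

A tame type $\tau$ is a sum of blocks $\bigoplus_{i=0}^{k-1}\omega_k^{mp^i}$, each consisting of $k$ distinct characters. Let $\mathsf T\subset GL_n(\mathbb F_p)$ be the product of the corresponding groups $\mathbb F_{p^k}^\times$, and let $\theta$ be the product of the Teichmüller lifts of the characters $x\mapsto x^m$. Then $V(\tau)=\pm R_{\mathsf T}(\theta)$ is the parabolic induction of the cuspidal representations attached to the blocks. The weight $\mathcal RF(b)$ is the regular Serre weight whose highest weight is congruent to $w_0b-\delta$ modulo $p-1$ ([H1], §6).

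For restricted $\xi$ set
$$b_\xi=(p-1)\delta+w_0\xi,\qquad F\langle\xi\rangle=F(b_\xi).$$
Every Serre weight has this form. A *contraction* of $\eta$ is a vector congruent to $\eta$ modulo $p-1$, obtained by replacing some (possibly none) of the gaps equal to $p-1$ by $0$. For $F[\eta]$ regular, the recipe reads:
$$F[\eta]\in W^?(\tau)\iff F\langle\xi\rangle\in\mathrm{JH}(\overline{V(\tau)})\text{ for some contraction }\xi\text{ of }\eta. \tag{1}$$

### 2.2 An identity for parabolic inductions

Let $P_j=M_jU_j$ be the upper triangular parabolic subgroup of type $(j,n-j)$, and let $\bar P_j=M_j\bar U_j$ be its opposite. If $F$ is a Serre weight, then $F^{U_j(\mathbb F_p)}$ is the irreducible $M_j(\mathbb F_p)$-module with the same highest weight, and it maps isomorphically onto $F_{\bar U_j(\mathbb F_p)}$ (cf. [H3], §2). We denote it by $F^{U_j}$ and set
$$I(F)=\mathrm{Ind}_{P_{n-1}(\mathbb F_p)}^{GL_n(\mathbb F_p)}F^{U_{n-1}}.$$
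This module has $F$ as a quotient. Its class in the Grothendieck group does not change if we induce from $\bar P_{n-1}$ instead.

**Lemma 2.1** *Let $F=F[h,c]$ be a Serre weight, with $h\in\mathbb Z^{n-1}$ and $h_1-h_{n-1}\le p$. In the Grothendieck group of $GL_n(\mathbb F_p)$ we have*
$$I(F)=\sum_{S\subset\{1,\dots,n-1\}}(-1)^{|S|}\,\big[\,h-p\mathbf 1_S,\ c+|S|\,\big].$$

**Proof** On $\mathbb P^{n-1}=GL_n/\bar P_{n-1}$ consider the tautological sequence $0\to\mathcal L\to\mathcal O^n\to\mathcal Q\to0$. The composite $\mathcal L\to\mathcal O^n=\mathrm{Fr}^*\mathcal O^n\to\mathrm{Fr}^*\mathcal Q$ is $GL_n(\mathbb F_p)$-equivariant. Its zero scheme is defined by the Dickson minors $X_iX_j^p-X_i^pX_j$, so it is the reduced scheme $\mathbb P^{n-1}(\mathbb F_p)$. The codimension of this scheme equals the rank of $\mathcal Q$. Hence the Koszul complex $\bigwedge^\bullet(\mathcal L\otimes\mathrm{Fr}^*\mathcal Q^\vee)$ resolves its structure sheaf.

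Tensor the resolution with the homogeneous bundle attached to $F^{U_{n-1}}$ and take Euler characteristics. The finite scheme contributes $I(F)$. By assumption $F^{U_{n-1}}$ is a dual Weyl module for $M_{n-1}$. The weights of the $t$th exterior power are the $te_n-p\mathbf 1_S$ with $|S|=t$. Brauer's formula ([J2], II.5.8) now gives the right hand side. ∎

For $n=2$ this is the familiar identity given by multiplication by the Dickson invariant; cf. [Re], §2.2.

### 2.3 An identity for Deligne–Lusztig representations

Let $\mathbf G_1$ be the first Frobenius kernel of $GL_n$ and $\mathbf T$ the diagonal torus. Denote by $\hat Z(b)$ and $\hat L(b)$ the baby Verma and the simple $\mathbf G_1\mathbf T$-modules of highest weight $b$. Let $\hat Q(b)$ be the projective cover of $\hat L(b)$, and put $\mathrm{St}=[p\delta]$. For restricted $\xi$ define
$$s_\xi(g)=[\hat Z((p-1)\delta+g):\hat L(b_\xi)],\qquad s_\xi=\sum\nolimits_g s_\xi(g)e^g.$$
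Then $\mathrm{ch}\,\hat Q(b_\xi)=\mathrm{St}\cdot s_\xi$, and $s_\xi$ is $S_n$-invariant ([J2], II.11.4 and II.11.7). Invariance and linkage ([J2], II.9.15) show that $s_\xi(\xi)=1$, and that $s_\xi(g)\ne0$ implies $g\preceq\xi$.

Let $\langle\ ,\ \rangle$ be the usual pairing of Brauer characters of $GL_n(\mathbb F_p)$. The next formula is due to Chastkofsky [Ch] and Jantzen [J1]. We include a proof because we need it for a group which is not semisimple.

**Lemma 2.2** *For any finite-dimensional algebraic $GL_n$-module $V$,*
$$\langle \mathrm{St}\cdot s_\xi,V\rangle=\sum_{\nu\ \mathrm{dominant}}[V\otimes L(\nu):L(b_\xi+p\nu)].$$

**Proof** Let $(\ ,\ )$ be the form on $\mathbb Z[\mathbb Z^n]^{S_n}$ for which the Weyl characters $\chi_\nu=[\nu+\delta]$ are orthonormal. A bar denotes the involution $e^g\mapsto e^{-g}$, and $\mathrm{CT}$ the constant term.

On the finite group we have $\mathrm{St}=\frac1{n!}\sum_w\mathrm{sgn}(w)\,\mathrm{Ind}_{\mathsf T_w}1$, where $\mathsf T_w$ is the torus of type $w$ ([DL], §7). The algebraic characters trivial on $\mathsf T_w$ are those in $(p-w)\mathbb Z^n$. Therefore
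$$\langle \mathrm{St}\cdot s_\xi,V\rangle=\frac1{n!}\sum_{\kappa\in\mathbb Z^n}\mathrm{CT}\big(\bar s_\xi\,\mathrm{ch}V\,e^{-p\kappa}A_\kappa\big)=\sum_\nu\big(s_\xi\,\mathrm{St}\,\chi_\nu^{(1)},\ \chi_\nu\,\mathrm{ch}V\big).$$
For the second equality we group the $\kappa$ into the orbits of the vectors $\nu+\delta$, and use $[p(\nu+\delta)]=\mathrm{St}\,\chi_\nu^{(1)}$.

Let $\phi_\xi$ be the linear map which sends $\mathrm{ch}L(b_\xi+p\nu)$ to $\mathrm{ch}L(\nu)$ for dominant $\nu$, and kills the other simple characters. By Steinberg's tensor product theorem, $\phi_\xi(\mathrm{ch}V')^{(1)}$ is the character of $\mathrm{Hom}_{\mathbf G_1}(\hat Q(b_\xi),V')$. Projective $\mathbf G_1\mathbf T$-modules are determined by their characters, so $\phi_\xi(f)=\phi_0(\bar s_\xi f)$. By linkage, $(\mathrm{St}\,\chi_\nu^{(1)},f)=(\chi_\nu,\phi_0(f))$.

The sum above is thus the trace of $f\mapsto\phi_\xi(f\,\mathrm{ch}V)$ in the basis $(\chi_\nu)$. This operator takes characters with weights of Euclidean norm at most $R$ to characters with weights of norm at most $(R+C)/p$, for a constant $C$. We may therefore compute its trace on the lattice of characters with weights of norm at most $R$, for $R$ large. This lattice has finite rank, and it also has a basis of simple characters. Using that basis gives the formula. ∎

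Set $c(\xi,\xi')=\langle\mathrm{St}\cdot s_\xi,F\langle\xi'\rangle\rangle$. By the lemma, $c(\xi,\xi')\ge0$ and $c(\xi,\xi)\ge1$. Let $\mathcal D(\tau)$ be the set of $g\in\mathbb Z^n$ whose segment $(g_1,\dots,g_k)$ in each block of $\tau$ satisfies $\sum g_ip^{i-1}\equiv m \pmod{p^k-1}$.

**Corollary 2.3** *For restricted $\xi$,*
$$\sum_{\xi'}c(\xi,\xi')\,[\overline{V(\tau)}:F\langle\xi'\rangle]=\sum_{g\in\mathcal D(\tau)}s_\xi(g), \tag{2}$$
*where $F\langle\xi'\rangle$ runs over the Serre weights. In particular, if $F\langle\xi\rangle$ occurs in $\overline{V(\tau)}$, then $g\preceq\xi$ for some $g\in\mathcal D(\tau)$.*

**Proof** Both sides equal $\langle\mathrm{St}\cdot s_\xi,\overline{V(\tau)}\rangle$, since $\mathrm{St}\otimes V(\tau)=\mathrm{Ind}_{\mathsf T}\theta$ ([DL], Proposition 7.3). ∎

We will also need a bound on two multiplicities.

**Lemma 2.4** *Let $p>2$ and let $b$ be restricted, with $b_i-b_{i+1}=p-2$ and $b_{i+1}-b_{i+2}=1$. Put $b'=b-e_i+e_{i+2}$. Then $[\nabla(b):L(b')]\le1$ and $[\hat Z(b):\hat L(b')]\le1$.*

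**Proof** The weight $b'$ has multiplicity at most $2$ in $\nabla(b)$ and in $\hat Z(b)$. It is therefore enough to show that it is a weight of $L(b)=\hat L(b)$. Let $v$ be a highest weight vector, and let $X_j,Y_j$ be the raising and lowering operators of the $j$th simple root. Then $X_iX_{i+1}Y_{i+1}Y_iv=2(p-2)v\ne0$. ∎

## 3 A non-generic tame type

Throughout this section $k\ge4$ and $p>k+1$. Let $d$ and $\tau_k$ be as in the introduction. With $x=(k-1,\dots,4,3)$, set
$$\mu=(x,0,-1,-p),\qquad \alpha=(x,0,1-p,-1-p),\qquad\beta=(x,-1,1-p,-p),$$
$$\gamma=(x,1,-p,-1-p),\qquad \zeta=w_0d.$$
All of these vectors except $\gamma$ are restricted.

### 3.1 Digit expansions

Let $\mathcal D$ be the set of $g\in\mathbb Z^k$ with $\sum g_ip^{i-1}\equiv m\pmod{p^k-1}$. Reading indices modulo $k$, its elements are the vectors
$$g_i=d_i+p\kappa_i-\kappa_{i-1},\qquad\kappa\in\mathbb Z^k. \tag{3}$$
Call a vector *small* if its entries lie in $[-2,k-1]$ and its sum is $|d|$. The integers in this interval are distinct modulo $p$.

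**Lemma 3.1** *If $g\in\mathcal D$ has all its entries $\le k-1$, then $|g|\le|d|$, with equality only for $g=d$. If $\xi$ is dominant and small, and $g\preceq\xi$ for some $g\in\mathcal D$, then $\xi=\zeta$.*

**Proof** If the largest entry $\kappa_i$ in (3) were positive, we would have $g_i\ge-1+(p-1)\ge k$. Hence all $\kappa_i\le0$, and the first claim follows from $|g|=|d|+(p-1)|\kappa|$. In the second claim we obtain $g=d$. Comparing residues modulo $p$ then gives $\xi=\zeta$. ∎

In particular, no nontrivial cyclic shift of $d$ lies in $\mathcal D$. The $k$ characters in $\tau_k$ are therefore distinct, and $\mathcal D=\mathcal D(\tau_k)$.

For $0\le t\le k-1$, let $Z_t$ be the multiset of entries of $(x,0,-1,t)$. Its sum is $|d|+t+1$. We say that a vector has *class $t$* if it is obtained from an ordering of $Z_t$ by subtracting $p$ from exactly $t+1$ entries, which we call *lowered*. Thus $\mu$ has class $0$, and $\alpha,\beta,\gamma$ have class $1$.

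**Lemma 3.2**

(a) *If $\eta$ is dominant of class $t$ and $g\preceq\eta$, then $g$ has class $t$.*

(b) *Exactly three elements of $\mathcal D$ have a class. They are the following permutations of $\mu$, $\beta$ and $\gamma$:*
$$g_\mu=(-1,0,-p,w_0x),\qquad g_\beta=(-1,-p,1-p,w_0x),\qquad g_\gamma=(-1-p,1,-p,w_0x).$$

**Proof** (a) The entries of $g$ lie in $[-1-p,k-1]$. An integer in this interval which is congruent to $z\in Z_t$ equals $z$ or $z-p$. The equality $|g|=|\eta|$ determines the number of lowered entries.

(b) Suppose $g\in\mathcal D$ has class $t$, and write $g_i=z_i-p\epsilon_i$ with $\epsilon_i\in\{0,1\}$. The vector $(z_i-\epsilon_{i-1})_i$ is small and belongs to $\mathcal D$, so it equals $d$. Hence $z_i=d_i+\epsilon_{i-1}$.

In particular $z_1,z_2,z_3\le1$. This forces $t\le1$, and then $\{z_1,z_2,z_3\}=\{-1,0,t\}$ and $\{z_4,\dots,z_k\}=\{3,\dots,k-1\}$. Among $d_4,\dots,d_k$, exactly $d_4=2$ is therefore increased. Among $d_1,d_2,d_3$, none is increased if $t=0$, and exactly one of the two zeros is increased if $t=1$. So $\epsilon$ is $e_3$, $e_2+e_3$ or $e_1+e_3$, and these choices give the three vectors. ∎

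Let $\eta$ be strictly decreasing of class $t$. Then $t\le k-2$, since $Z_{k-1}$ has a repeated element, and the lowered entries of $\eta$ are the last $t+1$. We call the gap just before them the *junction*. All the other gaps are at most $k<p-1$. The gaps of a strictly decreasing small vector are at most $3$.

Let $\mathcal E$ be the set of strictly decreasing restricted vectors which are either small, or of some class $t\ge1$ and different from $\beta$. The weights $F[\eta]$ with $\eta\in\mathcal E$ are regular, and $\alpha\in\mathcal E$. We normalize contractions of vectors in $\mathbb Z^k$ by keeping the first entry fixed.

**Lemma 3.3** *Let $\xi$ be a contraction of some $\eta\in\mathcal E$, and let $g\in\mathcal D$ satisfy $g\preceq\xi$. Then $\xi=\eta=\alpha$ and $g=g_\beta$.*

**Proof** If $\eta$ is small, then $\xi=\eta$ has distinct entries. This contradicts Lemma 3.1, so $\eta$ has a class $t\ge1$.

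Suppose $\xi\ne\eta$. Then $\xi$ is obtained by adding $p-1$ to the lowered entries of $\eta$. It is small, so $\xi=\zeta$. The only zero gap of $\zeta$ is followed by two entries, whence $t=1$. But then the entry $2$ of $\zeta$ belongs to $Z_1$, which is false.

Hence $\xi=\eta$. By Lemma 3.2, $t=1$ and $g$ is $g_\beta$ or $g_\gamma$. The last two entries of $\eta$ thus have sum at most $1-2p$. The lowered pair must be $\{1,0\}$, $\{1,-1\}$ or $\{0,-1\}$, so $\eta$ is $\beta$, $\alpha$ or $\gamma$. Only $\alpha$ belongs to $\mathcal E$, and $\gamma\not\le\alpha$. ∎

### 3.2 Jordan–Hölder constituents of $I(F[\mu])$

**Proposition 3.4** *The character $[\mu]$ is irreducible. Apart from one copy of $F[\mu]$, every constituent of $I(F[\mu])$ is of the form $F[\eta]$ with $\eta\in\mathcal E$.*

**Proof** A strictly decreasing vector of class $0$ must have one of the two zeros of $Z_0$ lowered, so it equals $\mu$. The first claim follows from linkage and Lemma 3.2(a).

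Apply Lemma 2.1 with $h=(x,0,-1)$ and $c=-p$. The vector attached to $S$ has class $|S|$. By Lemma 3.2(a),
$$I(F[\mu])=F[\mu]+\sum\nolimits_\eta n_\eta L[\eta],\qquad n_\eta\in\mathbb Z,$$
where $\eta$ runs over the strictly decreasing vectors of class at least $1$.

The terms with $|S|=1$ are $[\alpha]$, $-[\beta]$, and terms $\pm[\eta']$ in which $\eta'$ has least entry $1-p$. The last kind cannot contain $L[\beta]$, since $\beta$ has least entry $-p$. By Lemma 2.4, $L[\beta]$ occurs at most once in $[\alpha]$. Therefore $n_\beta\le0$.

It remains to examine $L[\eta]$ for $\eta\ne\beta$ of class $t\ge1$. We distinguish three cases.

*Case 1: the junction is smaller than $p$.* Then $\eta\in\mathcal E$.

*Case 2: the junction equals $p$.* Then $t$ is repeated in $Z_t$, and exactly $t$ entries of $h$ are smaller than $t$. The first condition means that $t=0$ or $t\ge3$. The number of smaller entries is then $1$ or $t-1$ respectively, so this case does not occur.

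*Case 3: the junction is larger than $p$.* Then $\eta=z-p\epsilon$, where $z$ is a strictly decreasing ordering of $Z_t$ and $\epsilon=(0,\dots,0,1,\dots,1)$. Steinberg's theorem gives $L[\eta]=L[z]\otimes L(-\epsilon)^{(1)}$. The Frobenius twist disappears on $GL_k(\mathbb F_p)$, and $[z]$ is irreducible. Hence, on this group,
$$L[\eta]=\sum\nolimits_{|S|=t+1}[z-\mathbf 1_S].$$
Each non-zero term comes from a strictly decreasing small vector. It is irreducible, as $k+1<p$. ∎

### 3.3 Predicted weights: the case of rank $k$

**Lemma 3.5** *Let $y$ be a vector, possibly empty, such that $(y,\alpha)$, $(y,\beta)$ and $(y,\zeta)$ are restricted. Then $s_{(y,\alpha)}(y,\beta)\le1$ and $c\big((y,\alpha),(y,\zeta)\big)\ge1$.*

**Proof** The first two gaps of $b_{(y,\beta)}$ are $p-2$ and $1$, and $b_{(y,\alpha)}=b_{(y,\beta)}-e_1+e_3$. By $S_n$-invariance and Lemma 2.4,
$$s_{(y,\alpha)}(y,\beta)=[\hat Z(b_{(y,\beta)}):\hat L(b_{(y,\alpha)})]\le1.$$

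Put $b=b_{(y,\zeta)}$. A direct computation gives
$$b_{(y,\alpha)}+p(e_1+e_2)=b+e_2+e_4. \tag{4}$$
By Lemma 2.2 with $\nu=e_1+e_2$, it suffices to show that $L(b+e_2+e_4)$ occurs in $L(b)\otimes\bigwedge^2$. By Pieri's rule it occurs in $\nabla(b)\otimes\bigwedge^2$. It therefore occurs in $L(b')\otimes\bigwedge^2$ for some constituent $L(b')$ of $\nabla(b)$.

Comparing highest weights, we get $b-e_1+e_4\le b'\le b$. So $b'=b-\sum_{i=1}^3c_i(e_i-e_{i+1})$ with $c_i\in\{0,1\}$. Modulo $p$, the first four entries of $b'+\delta$ are
$$(-1-c_1,\ c_1-c_2,\ c_2-c_3,\ 2+c_3).$$
By linkage they form a permutation of $(-1,0,0,2)$. The two outer entries are non-zero, so $c_1=c_2=c_3$. Since $-2\not\equiv-1,2$, the common value is $0$. Thus $b'=b$. ∎

**Theorem 3.6** *The weights $F\langle\zeta\rangle$ and $F\langle\mu\rangle$ occur in $\overline{V(\tau_k)}$. We have $F[\mu]\in W^?(\tau_k)$, and $F[\eta]\notin W^?(\tau_k)$ for all $\eta\in\mathcal E$.*

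**Proof** Let $\xi$ be $\zeta$ or $\mu$. The right hand side of (2) is positive, because $d,g_\mu\in\mathcal D$. So there are a constituent $F\langle\xi'\rangle$ of $\overline{V(\tau_k)}$ and a dominant $\nu$ such that $L(b_\xi+p\nu)$ occurs in $L(b_{\xi'})\otimes L(\nu)$. After changing $\xi'$ by a multiple of $(p-1)\mathbf 1$, we can assume $\nu_k=0$. If $\nu=0$, then $\xi'=\xi$, as desired.

Comparing highest weights gives $\xi'\le\xi+(p-1)w_0\nu$, so the entries of $\xi'$ are at most $k-1$. Corollary 2.3 and Lemma 3.1 then give
$$|\xi|+(p-1)|\nu|=|\xi'|\le|d|.$$
For $\xi=\zeta$ this forces $\nu=0$.

For $\xi=\mu$ the only other possibility is $\nu=e_1$. In that case $\xi'\le(x,0,-1,-1)$ is small, so $\xi'=\zeta$. The simple module of highest weight $b_\mu+pe_1=b_\zeta+e_1-e_2+e_4$ would then occur in some $\nabla(b_\zeta+e_i)$, and dominance forces $i=1$. But $b_\zeta+e_1+\delta$ has three entries divisible by $p$, while $b_\mu+pe_1+\delta$ has two. This contradicts linkage. The first assertion follows, and with it $F[\mu]\in W^?(\tau_k)$.

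By (1), Corollary 2.3 and Lemma 3.3, it remains to show that $F\langle\alpha\rangle$ does not occur in $\overline{V(\tau_k)}$. Take $\xi=\alpha$ in (2). By Lemmas 3.3 and 3.5,
$$[\overline{V(\tau_k)}:F\langle\alpha\rangle]+[\overline{V(\tau_k)}:F\langle\zeta\rangle]\ \le\ s_\alpha(\beta)\ \le\ 1.$$
The second multiplicity is positive, so the first vanishes. ∎

**Remark 3.7** By (4), the highest weights of $F\langle\alpha\rangle$ and $F\langle\zeta\rangle$ differ by $p(e_1+e_2)-(e_2+e_4)$. The operator $\mathcal R$ identifies weights which differ by $(p-1)(e_1+e_2)$, but not weights which differ by this twisted shift. This is why $F[\alpha]$ is lost. In the terminology of [GHS], $F[\alpha]$ is a shadow of the obvious weight $F[\beta]$, so the conjecture of that paper does predict it.

### 3.4 Predicted weights: the case of rank $2k$

Let now $n=2k$ and $p>n+3$. For $\xi\in\mathbb Z^k$ put $\xi^*=n\mathbf 1-w_0\xi$. Define
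$$\tilde\tau=(\tau_k^\vee\otimes\omega^n)\oplus\tau_k,\qquad\text{so that}\qquad\mathcal D(\tilde\tau)=\{(n\mathbf 1-g',g):g,g'\in\mathcal D\}.$$
The last entry of $\mu^*$ is $k+1$. For $\eta\in\mathcal E\cup\{\mu,\beta,\zeta\}$, the middle gap of $(\mu^*,\eta)$ therefore lies in $[2,k+2]\subset[2,p-2]$. In particular $F[\mu^*,\eta]$ is regular for $\eta\in\mathcal E\cup\{\mu\}$.

**Lemma 3.8** *If $g\in\mathcal D$ has its entries in $[-1-p,n+p]$, then in (3) all the integers $d_i-\kappa_{i-1}$ lie in $[-2,k]$. The $n$ characters in $\tilde\tau$ are distinct.*

**Proof** If $\max\kappa_i\ge2$, some entry of $g$ is at least $2p-3>n+p$. If $\min\kappa_i\le-2$, some entry is at most $k+1-2p<-1-p$. Hence all $\kappa_i\in[-1,1]$, which proves the first claim.

The integers in $[-2,n+1]$ are distinct modulo $p$, and the entries of $n\mathbf 1-d$ lie in $[k+1,n+1]$. So no cyclic shift of $n\mathbf 1-d$ belongs to $\mathcal D$, and the two blocks of $\tilde\tau$ are disjoint. ∎

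**Theorem 3.9** *For all $\eta\in\mathcal E$ we have $F[\mu^*,\eta]\notin W^?(\tilde\tau)$.*

**Proof** Up to multiples of $(p-1)\mathbf 1$, the contractions of $(\mu^*,\eta)$ are the vectors $(\xi_0^*,\xi)$, where $\xi$ is a contraction of $\eta$ and $\xi_0$ is $\mu$ or $(x,0,-1,-1)$. Suppose that $(n\mathbf 1-g',g)\preceq(\xi_0^*,\xi)$ with $g,g'\in\mathcal D$.

The entries of $\xi_0^*$ are congruent modulo $p$ to integers in $[k+1,n+1]$. Those of $\xi$ are congruent to integers $z_i\in[-2,k-1]$. By Lemma 3.8, the vector $(d_i-\kappa_{i-1})_i$ attached to $g$ is a permutation of $z$. Since $\xi$ is small or has a class, it follows that
$$|g|=|z|-p\,(|z|-|d|)=|\xi|.$$
Comparing sums of smallest entries now gives $g\preceq\xi$. Comparing sums of largest entries gives $n\mathbf 1-g'\preceq\xi_0^*$, that is, $g'\preceq\xi_0$.

By Lemmas 3.1 and 3.2, $\xi_0=\mu$ and $g'=g_\mu$. By Lemma 3.3, $\xi=\alpha$ and $g=g_\beta$. So we only need to exclude $F\langle\mu^*,\alpha\rangle$ from $\overline{V(\tilde\tau)}$. Formula (2) and Lemma 3.5 give
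$$[\overline{V(\tilde\tau)}:F\langle\mu^*,\alpha\rangle]+[\overline{V(\tilde\tau)}:F\langle\mu^*,\zeta\rangle]\le1.$$

Now $F\langle\mu^*,\zeta\rangle$ is a quotient of the parabolic induction of
$$F\langle\mu^*,\zeta\rangle^{U_k}=F\langle\zeta\rangle\boxtimes\big(F\langle\mu\rangle^\vee\otimes{\det}^n\big).$$
By Theorem 3.6, this module occurs in the reduction of $V(\tau_k)\boxtimes V(\tau_k^\vee\otimes\omega^n)$, whose induction is $V(\tilde\tau)$. The second multiplicity is therefore positive, and the first vanishes. ∎

# Part II. Serre weights for automorphic forms

## 4 Weight cycling and definite unitary groups

### 4.1 Hecke operators at $p$

Let $G=GL_n(\mathbb Q_p)$ and $K=GL_n(\mathbb Z_p)$, and write $\mathrm{ind}$ for compact induction from $K$ to $G$. Let $t_j=\mathrm{diag}(1,\dots,1,p,\dots,p)$, with $j$ entries equal to $1$. For a Serre weight $V$, let $T_j\in\mathrm{End}_G(\mathrm{ind}\,V)$ be the operator supported on $Kt_jK$ whose value at $t_j$ is the projector $V\to V_{\bar U_j}\simeq V^{U_j}\subset V$.

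The next lemma is the weight cycling argument of Buzzard and Emerton–Gee–Herzig ([EGH], §2).

**Lemma 4.1** *Let $F$ be a Serre weight. The endomorphism $T_1$ of $\mathrm{ind}\,F^\vee$ is an injection followed by a surjection. The cokernel of the first map and the kernel of the second have finite filtrations with graded pieces $\mathrm{ind}\,F'^\vee$, where $F'$ runs over the constituents of $I(F)$ with one copy of $F$ removed.*

**Proof** Put $V=F^\vee$ and $\sigma=V^{U_1}$. Frobenius reciprocity gives maps $V\hookrightarrow\mathrm{Ind}_{\bar P_1}\sigma$ and $\mathrm{Ind}_{P_1}\sigma\twoheadrightarrow V$ of $GL_n(\mathbb F_p)$-modules. Both induced modules have the same constituents as $I(F)^\vee$. The element $t_1$ conjugates the parahoric subgroup attached to $\bar P_1$ onto the one attached to $P_1$, compatibly with their actions on $\sigma$. We obtain maps
$$\mathrm{ind}\,V\hookrightarrow\mathrm{ind}\,\mathrm{Ind}_{\bar P_1}\sigma\simeq\mathrm{ind}\,\mathrm{Ind}_{P_1}\sigma\twoheadrightarrow\mathrm{ind}\,V.$$
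Their composite is supported on $Kt_1K$, and its value at $t_1$ is the projector onto $\sigma$. ∎

We recall how these operators lift. Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_p$. For restricted $\lambda$, let $W_\lambda$ be the dual Weyl module over $\mathcal O$, and put $\Lambda=W_\lambda^\vee$. The functions $g\mapsto p^{\lambda_1+\dots+\lambda_{n-j}}g$ on $Kt_jK$ define commuting endomorphisms $T_j$ of $\mathrm{ind}\,\Lambda$.

On the reduction $\bar\Lambda$, the value of $T_j$ at $t_j$ is the projector onto the weight spaces whose weights differ from the highest weight by roots of $M_j$ and their sums. Hence $T_j$ preserves $\mathrm{ind}\,V'$ for every algebraic submodule $V'\subset\bar\Lambda$. On the subquotient $\mathrm{ind}\,F(\lambda)^\vee$ it induces the operator defined above.

Let $\Pi_p$ be an irreducible unramified $\bar{\mathbb Q}_p$-representation of $G$. Let $a_j$ be the eigenvalue on $\Pi_p^K$ of the double coset of $\mathrm{diag}(p,\dots,p,1,\dots,1)$, with $j$ entries equal to $p$. The *Hecke polynomial* of $\Pi_p$ is $\sum_j(-1)^jp^{j(j-1)/2}a_jX^j$. The operator $T_j$ acts on $\mathrm{Hom}_G(\mathrm{ind}\,\Lambda,\Pi_p\otimes\Lambda)=\Pi_p^K$ by $p^{\lambda_1+\dots+\lambda_{n-j}}a_j/a_n$. In our applications $v_p(a_n)=|\lambda|$, so this eigenvalue has valuation
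$$v_p(a_j)-(\lambda_{n-j+1}+\dots+\lambda_n). \tag{5}$$

### 4.2 Definite unitary groups

We use the setting of [EGH], §7. Let $E/E^+$ be a CM extension which is unramified at all finite places and split at all places above $p$. Let $\mathcal G/E^+$ be a unitary group in $k$ variables attached to it, compact at infinity and quasi-split at all finite places. Fix a place $v=ww^c$ with $E_v^+=\mathbb Q_p$, and identify $\mathcal G(E^+_v)$ with $GL_k(E_w)$.

For a level $K^v$ away from $v$ and a $K$-module $V$, let $S(K^v,V)$ be the space of algebraic automorphic forms of level $K^vK$ with coefficients in $V$. If $K^v$ is small enough, this functor is exact in $V$.

Let $\bar r:\mathrm{Gal}(\bar E/E)\to GL_k(\bar{\mathbb F}_p)$ be irreducible and attached to a maximal ideal $\mathfrak m$ of the Hecke algebra away from $p$ and the level. Let $W_v(\bar r)$ be the set of Serre weights $F$ with $S(K^v,F)_{\mathfrak m}\ne0$ for some $K^v$.

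An eigenform in $S(K^v,W_\lambda)_{\mathfrak m}\otimes\bar{\mathbb Q}_p$ gives a lift $r$ of $\bar r$ which is crystalline at $w$, with Hodge–Tate weights $\lambda+\delta$. Its Hecke polynomial at $w$ is $\det(1-\varphi X)$ on $D_{\rm cris}(r^\vee|_{G_{E_w}})$ ([EGH], §7.2). Our $r$ is dual to the representation of loc. cit., in order to match the normalization of [H1].

The analogue of Herzig's conjecture asserts that, for tame $\bar r|_{I_w}$, the regular weights in $W_v(\bar r)$ are exactly those of $W^?(\bar r|_{I_w})$.

We will use the following consequence of the main theorem of [BGK]:

> If a crystalline representation of $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ has Hodge–Tate weights $\eta$ and irreducible reduction of inertial type $\tau$, then $g\preceq\eta$ for some $g\in\mathcal D(\tau)$.

**Theorem 4.2** *Let $k\ge4$ and $p>k+1$, and assume $\bar r|_{I_w}\simeq\tau_k$.*

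(a) *If $F[\mu]\in W_v(\bar r)$, then $F[\eta]\in W_v(\bar r)$ for some $\eta\in\mathcal E$.*

(b) *The set of regular weights in $W_v(\bar r)$ differs from $W^?(\tau_k)$.*

(c) *If $F[\mu]\in W_v(\bar r)$, then $F[\alpha]\in W_v(\bar r)$.*

**Proof** (a) Suppose not, and choose a small $K^v$ with $S(K^v,F[\mu])_{\mathfrak m}\ne0$. Let $\pi$ be the smooth $G$-representation of mod $p$ forms of level $K^v$, localized at $\mathfrak m$. Then $S(K^v,V)_{\mathfrak m}=\mathrm{Hom}_G(\mathrm{ind}\,V^\vee,\pi)$. By exactness, Lemma 4.1 and Proposition 3.4, $T_1$ is invertible on $S(K^v,F[\mu])_{\mathfrak m}$.

Put $\lambda=\mu-\delta$. By Proposition 3.4, $F[\mu]$ is the reduction of $W_\lambda$. So there is an eigenform in $S(K^v,W_\lambda)_{\mathfrak m}\otimes\bar{\mathbb Q}_p$ whose $T_1$-eigenvalue is a unit ([DS], Lemme 6.11). By (5), the trace of $\varphi$ has valuation $\lambda_k=\mu_k$, which is the least jump of the Hodge filtration.

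Some eigenline of $\varphi$ thus has slope at most $\mu_k$. By weak admissibility, its slope and its Hodge number both equal $\mu_k$, so it is a weakly admissible subobject. Hence $r|_{G_{E_w}}$ is reducible. This is impossible, since Frobenius permutes transitively the $k$ distinct characters of $\tau_k$.

(b) This follows from (a) and Theorem 3.6.

(c) Let $\eta$ be as in (a). By exactness, $S(K^v,W_{\eta-\delta})_{\mathfrak m}\ne0$. So $\bar r|_{G_{E_w}}$ has a crystalline lift with Hodge–Tate weights $\eta$. By [BGK] and Lemma 3.3, $\eta=\alpha$. ∎

**Remark 4.3** Automorphic representations $\bar r$ as in the theorem exist. Indeed, an extension of $\tau_k$ to $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ has a potentially diagonalizable lift with Hodge–Tate weights $\mu$, induced from a crystalline character with labelled weights $g_\mu$. Since $p\nmid2k$, the globalization result of [EG], Appendix A, applies.

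## 5 Galois representations of $\mathbb Q$

Throughout this section $n=2k\ge8$ and $p>n+3$. We set $\lambda=(\mu^*,\mu)-\delta$.

### 5.1 Automorphic inductions

As in [H1], §10, we obtain cohomology classes from Hecke characters.

**Proposition 5.1** *There are infinitely many irreducible, odd representations $\rho$ with $\rho|_{I_p}\simeq\tilde\tau$ and with the following property. For some $N$ prime to $p$, $\rho$ is attached to a cuspidal representation $\Pi$ contributing to $H^*(\Gamma_1(N),W_\lambda\otimes\bar{\mathbb Q}_p)$, on which $T_1$ acts by zero and $T_k$ acts by a unit.*

**Proof** By the Grunwald–Wang theorem, there is a totally real cyclic field of degree $k$ in which $p$ is inert. Let $E$ be its compositum with an imaginary quadratic field $E_0$ in which $p$ splits. Then $p\mathcal O_E=\mathfrak p\bar{\mathfrak p}$. Number the embeddings $\sigma_1,\dots,\sigma_k:E\to\bar{\mathbb Q}_p$ inducing $\mathfrak p$ so that $\sigma_{i+1}=\mathrm{Frob}\circ\sigma_i$, with $\mathrm{Frob}$ the arithmetic Frobenius. Set
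$$h_{\sigma_i}=(g_\mu)_i,\qquad h_{\bar\sigma_i}=n-(g_\mu)_i.$$

Since $h_\sigma+h_{\bar\sigma}$ is constant, the character $u\mapsto\prod_\sigma\sigma(u)^{h_\sigma}$ has finite order on $\mathcal O_E^\times$. By Chevalley's theorem on units, it is trivial on the units congruent to $1$ modulo some ideal $\mathfrak f$ prime to $p$. So there is an algebraic Hecke character $\psi$ of modulus $\mathfrak f$ with $\psi((u))=\prod_\sigma\sigma(u)^{h_\sigma}$ for $u\equiv1\pmod{\mathfrak f}$.

Let $\bar\psi$ be the mod $p$ Galois character which sends an arithmetic Frobenius at $\mathfrak l$ to the reduction of $\psi(\mathfrak l)$. Put $\rho=\mathrm{Ind}_E^{\mathbb Q}\bar\psi$. On inertia above $p$, $\bar\psi$ is the product of the fundamental characters raised to the powers $h_\sigma$. Since $g_\mu\in\mathcal D$, we get $\rho|_{I_p}\simeq\tilde\tau$.

By Lemma 3.8 the conjugates of $\bar\psi$ are distinct, so $\rho$ is irreducible. Complex conjugation has trace zero on $\rho$ and permutes these conjugates without fixed points, so $\rho$ is odd. The splitting field of $\rho$ contains $E_0$. Varying $E_0$ therefore gives infinitely many $\rho$.

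As $E/\mathbb Q$ is abelian, $\psi$ has an automorphic induction to $GL_n(\mathbb A_{\mathbb Q})$, compatible with local induction at every place ([AC], Chapter 3, §6; [Hn]). It is cuspidal because the conjugates of $\psi$ are distinct. Its algebraic normalization $\Pi$ is regular algebraic, since the $h_\sigma$ are the distinct entries of $\lambda+\delta$. Hence $\Pi$ contributes to $H^*(\Gamma_1(N),W_\lambda\otimes\bar{\mathbb Q}_p)$, where $N$ is its conductor ([Cl], §3.5; [H1], §10).

The representation $\Pi$ is unramified at $p$, with Hecke polynomial
$$\big(1-\psi(\mathfrak p)X^k\big)\big(1-\psi(\bar{\mathfrak p})X^k\big).$$
Here $v_p(\psi(\mathfrak p))=|\mu|<|\mu^*|=v_p(\psi(\bar{\mathfrak p}))$. Thus $a_1=0$, $v_p(a_n)=|\lambda|$, and
$$v_p(a_k)=|\mu|-\tfrac{k(k-1)}2=\lambda_{k+1}+\dots+\lambda_n.$$
We conclude by (5). ∎

### 5.2 Reduction modulo $p$

Fix $\rho$ and $N$ as in Proposition 5.1. Let $K^p$ be the prime-to-$p$ part of the adelic level subgroup $K_1(N)$. For a $G$-module $\Sigma$, consider the $p$-arithmetic homology
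$$\mathcal H_e(\Sigma)=H_e\big(GL_n(\mathbb Q)^+,\ \mathbb Z[GL_n(\mathbb A^{p,\infty})/K^p]\otimes\Sigma\big).$$
This is a homological functor which commutes with direct limits.

The group $GL_n(\mathbb Q)^+$ acts transitively on $GL_n(\mathbb A^\infty)/K^pK$, with stabilizer $\Gamma_1(N)$. By Shapiro's lemma, $\mathcal H_e(\mathrm{ind}\,V)=H_e(\Gamma_1(N),V)$. Over a field, this space is dual to $H^e(\Gamma_1(N),V^\vee)$.

The Hecke operators away from $Np$ act on the functor $\mathcal H_e$. We normalize them to be the transposes of the operators on cohomology, and we let $\mathfrak m$ be the maximal ideal attached to $\rho$. For a regular Serre weight $F$ we then have
$$\mathcal H_*(\mathrm{ind}\,F^\vee)_{\mathfrak m}\ne0\ \Longrightarrow\ F\in W(\rho). \tag{6}$$

**Lemma 5.2** *The operator $T_1$ is not invertible on $\mathcal H_*(\mathrm{ind}\,F(\lambda)^\vee)_{\mathfrak m}[T_k^{-1}]$.*

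**Proof** Adjoin $T_1$ and $T_k$ to the Hecke algebra. By Proposition 5.1, there is a maximal ideal $\mathfrak n\supset\mathfrak m$ with $T_1\in\mathfrak n$, $T_k\notin\mathfrak n$ and $\mathcal H_*(\mathrm{ind}\,\Lambda)_{\mathfrak n}\ne0$. This module is finitely generated over $\mathcal O$, so Nakayama's lemma gives $\mathcal H_*(\mathrm{ind}\,\bar\Lambda)_{\mathfrak n}\neq0$. Hence $\mathcal H_*(\mathrm{ind}\,L)_{\mathfrak n}\ne0$ for some algebraic composition factor $L$ of $\bar\Lambda$, endowed with the induced operators.

The image of the projector defining $T_k$ on $\bar\Lambda$ has the character of a Weyl module for $M_k=GL_k\times GL_k$. Its two factors are twists of $[\mu]$ and of its dual, so it is irreducible by Proposition 3.4. The projector therefore vanishes on every composition factor other than $L(\lambda)^\vee$. Since $T_k\notin\mathfrak n$, we get $L=L(\lambda)^\vee$, and the lemma follows. ∎

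### 5.3 Main theorem

Let $M=M_k(\mathbb Q_p)$, and write $\mathrm{ind}^M$ for compact induction from $M_k(\mathbb Z_p)$ to $M$. We use the comparison theorem of Herzig and Henniart–Vignéras ([H3], Theorem 3.1; [HV], Proposition 1.1 and Theorem 1.2). If $V=F(b)$ with $b_k>b_{k+1}$, there is an isomorphism
$$(\mathrm{ind}\,V)[T_k^{-1}]\ \simeq\ \mathrm{Ind}_{\bar P_k(\mathbb Q_p)}^G\big(\mathrm{ind}^MV^{U_k}\big), \tag{7}$$
which is equivariant for the partial Satake transform.

This transform takes $T_j$ to the corresponding operator for $M$, supported on the double coset of $t_j$. Indeed, as $t_j$ is minuscule, the two operators have the same full Satake transform ([H2], Proposition 1.4), and Satake transforms are injective and transitive. In particular, under (7), $T_1T_k^{-1}$ corresponds to the operator $T_1$ of the first factor of $M$.

**Theorem 5.3** *Let $\rho$ be as in Proposition 5.1. There is $\eta\in\mathcal E$ such that $F[\mu^*,\eta]$ belongs to $W(\rho)$ but not to $W^?(\rho|_{I_p})$.*

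**Proof** By Theorem 3.9, it suffices to find $\eta\in\mathcal E$ with $F[\mu^*,\eta]\in W(\rho)$. Suppose there is none. Since parabolic induction is exact,
$$\mathcal H^M_e(\Sigma)=\mathcal H_e\big(\mathrm{Ind}_{\bar P_k(\mathbb Q_p)}^G\Sigma\big)_{\mathfrak m}$$
is a homological functor on smooth mod $p$ representations of $M$.

For $\eta\in\mathcal E\cup\{\mu\}$ we have
$$\big(F[\mu^*,\eta]^\vee\big)^{U_k}=F[\eta]^\vee\boxtimes\sigma,\qquad\sigma=F[\mu^*]^\vee\otimes{\det}^k.$$
The middle gap of $(\mu^*,\eta)$ is at least $2$, so (7) applies and gives
$$\mathcal H^M_*\big(\mathrm{ind}^M(F[\eta]^\vee\boxtimes\sigma)\big)\simeq\mathcal H_*\big(\mathrm{ind}\,F[\mu^*,\eta]^\vee\big)_{\mathfrak m}[T_k^{-1}]. \tag{8}$$
The weights $F[\mu^*,\eta]$ are regular. By (6) and our assumption, the groups (8) vanish in all degrees for every $\eta\in\mathcal E$.

Apply Lemma 4.1 to the weight $F[\mu]$ of the first factor of $M$, and tensor with the compact induction of $\sigma$ on the second factor. By Proposition 3.4, the resulting cokernel and kernel are filtered by modules $\mathrm{ind}^M(F[\eta]^\vee\boxtimes\sigma)$ with $\eta\in\mathcal E$. They are therefore killed by $\mathcal H^M_*$.

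The long exact sequences now show that $T_1T_k^{-1}$ is invertible on (8) for $\eta=\mu$. This contradicts Lemma 5.2. ∎

Theorem B follows from Proposition 5.1 and Theorem 5.3.

## References

[AC] J. Arthur and L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120, 1989.

[BGK] B. Bhatt, T. Gee and M. Kisin, *Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance*, arXiv:2607.08660.

[BLL] R. Bartlett, B. V. Le Hung and B. Levin, *Resolutions of spaces of crystalline representations and modularity*, with an appendix by A. Dotto, arXiv:2604.17466.

[Ch] L. Chastkofsky, *Projective characters for finite Chevalley groups*, J. Algebra 69 (1981).

[Cl] L. Clozel, *Motifs et formes automorphes: applications du principe de fonctorialité*, in Automorphic forms, Shimura varieties, and $L$-functions I, 1990.

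[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[DS] P. Deligne and J.-P. Serre, *Formes modulaires de poids 1*, Ann. Sci. École Norm. Sup. 7 (1974).

[EG] M. Emerton and T. Gee, *A geometric perspective on the Breuil–Mézard conjecture*, J. Inst. Math. Jussieu 13 (2014).

[EGH] M. Emerton, T. Gee and F. Herzig, *Weight cycling and Serre-type conjectures for unitary groups*, Duke Math. J. 162 (2013).

[GHS] T. Gee, F. Herzig and D. Savitt, *General Serre weight conjectures*, J. Eur. Math. Soc. 20 (2018).

[H1] F. Herzig, *The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations*, Duke Math. J. 149 (2009).

[H2] F. Herzig, *A Satake isomorphism in characteristic $p$*, Compos. Math. 147 (2011).

[H3] F. Herzig, *The classification of irreducible admissible mod $p$ representations of a $p$-adic $GL_n$*, Invent. Math. 186 (2011).

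[Hn] G. Henniart, *Induction automorphe globale pour les corps de nombres*, Bull. Soc. Math. France 140 (2012).

[HV] G. Henniart and M.-F. Vignéras, *Comparison of compact induction with parabolic induction*, Pacific J. Math. 260 (2012); numbering as in arXiv:1111.7276.

[J1] J. C. Jantzen, *Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig*, J. Algebra 70 (1981).

[J2] J. C. Jantzen, *Representations of algebraic groups*, second edition, Amer. Math. Soc., 2003.

[LL] D. Le and B. V. Le Hung, *The weight part of Serre's conjecture over CM fields*, arXiv:2501.02382.

[LLL] D. Le, B. V. Le Hung and B. Levin, *Weight elimination in Serre-type conjectures*, Duke Math. J. 168 (2019).

[LLLM] D. Le, B. V. Le Hung, B. Levin and S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).

[Re] D. A. Reduzzi, *Cohomological weight shiftings for automorphic forms on definite quaternion algebras*, arXiv:1110.6871.
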